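\documentclass[11pt,oneside]{article}
\usepackage[margin=22truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\divx}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e}
\newcommand{\A}{\mathsf A}
\newcommand{\B}{\mathsf B}
\newcommand{\D}{\mathsf D}
\allowdisplaybreaks

\title{Optimal gradient regularity in the plane for elliptic and parabolic equations involving the one-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal interior regularity of weak solutions to $-\Delta_1u-\Delta_pu=f$ in two dimensions, for bounded $f$. If $p>5/3$, the gradient is H\"older continuous across the facet with exponent $\frac{2}{3(p-1)}$, and this exponent cannot be increased. If $1<p\le5/3$, every exponent below one is admissible, and the gradient is Lipschitz when $f$ is H\"older continuous. We also prove that the curves bounding a facet are of class $C^{1,1/2}$, which is again optimal. The results extend to parabolic solutions with a locally bounded time derivative. In particular, the velocity of a Bingham fluid in a pipe is $C^{1,2/3}$ in space. The proof combines a minimum principle in the hodograph plane with a count of sign changes against radial solutions.
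\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
We study the best possible regularity of weak solutions to
\begin{equation}\label{E}
-\Delta_1u-\Delta_pu=f\quad\text{in }\Omega
\end{equation}
and to its parabolic counterpart
\begin{equation}\label{P}
\partial_tu-\Delta_1u-\Delta_pu=f\quad\text{in }\Omega_T\coloneqq\Omega\times(0,T).
\end{equation}
Here $\Omega\subset\R^2$ is a bounded Lipschitz domain, $1<p<\infty$, the force $f$ is bounded, and $\Delta_su\coloneqq\divx(|\nabla u|^{s-2}\nabla u)$.

The ellipticity ratio of these equations blows up like $|\nabla u|^{1-p}$ near the facet $\{\nabla u=0\}$. Tsubouchi \cite{T1,T2} proved, in every dimension, that $\nabla u$ is nevertheless continuous. In \cite[\S1.1]{T2} he asked whether it is H\"older continuous. As an indication of the best regularity one can hope for, he pointed to the radial solution $(|x|-1)_+^{p'}/p'$, where $p'=p/(p-1)$. Its gradient vanishes to order $1/(p-1)$ at the facet, and so is Lipschitz when $p=2$.

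We answer the question in the plane and find the exact exponent. It is
\[
\alpha_p\coloneqq\frac{2}{3(p-1)}
\]
whenever this number is less than one. The exponent is smaller than the radial one because a facet can have cusps. Our main result says that no behavior worse than a cusp occurs. It needs no assumption on the shape of the facet, and no sign or continuity condition on $f$.

\subsection{Our strategy}
Put $m\coloneqq|\nabla u|^{p-1}$ and let $\theta$ be the angle of $\nabla u$. Near a point where $m$ is small, \eqref{E} becomes uniformly elliptic on ellipses of length $\ell$ along the level curve and width $\sqrt m\,\ell$ across it. Let $r(x)$ be the largest length for which $u$ is nearly affine on the ellipse centered at $x$. Our theorems follow from the estimate
\begin{equation}\label{goal}
r(x)\ge c\,m(x).
\end{equation}
It says that the ellipse has width at least $c\,m^{3/2}=c|\nabla u|^{1/\alpha_p}$.

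To see why \eqref{goal} should hold, let $f=0$ and regard $x$ as a function of $(\theta,m)$. Let $\B$ be the component of $\partial x/\partial m$ along the level curve. To leading order for small $m$, it solves
\[
\B_{\theta\theta}+(p-1)m\B_{mm}+(2p-1)\B_m=0.
\]
The function $1/m$ is a supersolution of this equation and blows up at the facet. Hence $|\B|$ obeys a minimum principle that needs no boundary information on the facet, provided $\B$ does not vanish. A positive lower bound for $|\B|$ gives \eqref{goal}.

At a zero of $\B$, the solution has second-order contact with a radial solution $S$, so $u-S$ changes sign at least six times around that point. If the level curve is strongly curved there, we find a hexagon around the point on whose boundary $u-S$ changes sign at most four times. This contradicts the comparison principle. Points where the level curve is only mildly curved are harmless.

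To construct the hexagon we must control the direction of $\nabla u$ even where $|\nabla u|$ is extremely small. We obtain this control from a stream function of the stress. The force is handled by replacing $\nabla^2u$ with a local average, at the cost of errors that are positive powers of $m$.

\subsection{Literature overview and comparisons}
For $p=2$, the study of \eqref{E} and \eqref{P} goes back to Mosolov--Miasnikov \cite{MM} and Duvaut--Lions \cite[Chapter VI]{DL}. Brezis \cite{Br1} proved $H^2$-regularity, and Fuchs--Seregin \cite{FS} treat the full Bingham system. Continuity of the gradient was proved for convex solutions by Giga--Tsubouchi \cite{GiT}, and in general by Tsubouchi \cite{T1,T2,T3}. The H\"older problem is restated in \cite[\S1.2]{T3}. The method of \cite{T1,T2,T3} estimates a gradient truncated near the facet, like the work on widely degenerate equations in \cite{SV,CF,BDGP}. Its exponents deteriorate as the truncation is removed. We use the continuity theorem of \cite{T1,T2} as our starting point.

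For the planar $p$-Laplacian, sharp exponents were found by Iwaniec--Manfredi \cite{IM} for $f=0$ and by Ara\'ujo--Teixeira--Urbano \cite{ATU} for bounded $f$. Those results rest on the quasiregularity of the gradient of a $p$-harmonic function, which has no counterpart for \eqref{E}.

As $m\to0$, our rescaled equation tends to a one-dimensional first-order mean field game. For that system, Cardaliaguet--Munoz--Porretta \cite{CMP} proved H\"older estimates up to the free boundary by intrinsic scaling, for a density supported on one interval with non-degenerate edges. Munoz \cite{Mu} then obtained the optimal regularity in that setting. Such hypotheses exclude the cusps that decide the exponent here.

Several of our tools are classical. Counting sign changes against an osculating solution goes back to Rad\'o, and Finn--Osserman \cite{FO} used it to bound the curvature of minimal graphs. Nearly straight curves of steepest ascent, and planar separation arguments, are familiar from the theory of $\infty$-harmonic functions \cite{CE,Sa}; see \cite{Bru,Xu} for recent work on that theory in the plane. Hodograph solutions of viscoplastic flows are well known in mechanics \cite{Cr}. The example in Section \ref{S6} is of this type, and its stress inside the facet is the rotated gradient of Aronsson's function \cite{Ar}. Our contribution is the regularity estimate that matches this example.

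\subsection{Mathematical models}
For $p=2$, equation \eqref{P} governs the axial velocity of a Bingham fluid in a pipe with cross-section $\Omega$. The force is the pressure drop, and $u=0$ on the wall. Other values of $p$ describe Herschel--Bulkley fluids. The facet is the region that moves rigidly, and its boundary is called the yield curve. The operator with $p=3$ appears in Spohn's model of crystal surfaces \cite{Sp}. All these models are two-dimensional, and $\alpha_2=2/3$, $\alpha_3=1/3$.

\subsection{Notations, main results and outline of the paper}
We write $B_\rho(x)$ for an open disc, $B_\rho\coloneqq B_\rho(0)$, $z^\perp\coloneqq(-z_2,z_1)$ and $\e\coloneqq(0,1)$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $p$.

\begin{definition}
A function $u\in W^{1,p}(\Omega)$ is a \emph{weak solution} to \eqref{E} if there is a measurable vector field $Z$ with $|Z|\le1$ and $Z\cdot\nabla u=|\nabla u|$ a.e., such that the \emph{stress} $\sigma\coloneqq Z+|\nabla u|^{p-2}\nabla u$ satisfies $-\divx\sigma=f$ in distributions. Weak solutions to \eqref{P} are defined in the same way, in the class $L^p(0,T;W^{1,p}(\Omega))\cap C([0,T];L^2(\Omega))$.
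\end{definition}

We use the following known result; see \cite[Theorem 1.1]{T1} and \cite[Theorem 1.2]{T2}. Its second sentence follows from the Lipschitz bound and the H\"older bounds for truncated gradients in \cite[\S2.3]{T2}.

\begin{theorem}[Tsubouchi]\label{known}
For bounded $f$, weak solutions to \eqref{E} and \eqref{P} have continuous spatial gradients. On a compact subset of the domain, $\sup|\nabla u|$ and a modulus of continuity of $\nabla u$ are controlled by $p$, $\|f\|_{L^\infty}$, $\|\nabla u\|_{L^p}$, the subset and the domain.
\end{theorem}

The set $Y\coloneqq\{\nabla u\ne0\}$ is therefore open. On $Y$ we put
\[
\nu\coloneqq\nabla u/|\nabla u|=(\cos\theta,\sin\theta),\qquad\tau\coloneqq\nu^\perp,
\]
so that $\sigma=(1+m)\nu$. Subscripts $\tau$ and $\nu$ denote directional derivatives. Our main results are as follows.

\begin{theorem}\label{main}
Let $u$ be a weak solution to \eqref{E} with $f\in L^\infty(\Omega)$. Then
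\[
u\in C^{1,\alpha}_{\rm loc}(\Omega)\quad\text{for every }\alpha\in(0,1)\text{ with }\alpha\le\alpha_p .
\]
In particular, $u\in C^{1,\alpha_p}_{\rm loc}(\Omega)$ if $p>5/3$. The $C^{0,\alpha}$-norm of $\nabla u$ on $\Omega'\Subset\Omega$ is bounded in terms of $p$, $\alpha$, $\|f\|_{L^\infty}$, $\|\nabla u\|_{L^p}$, $\Omega'$ and $\Omega$.

If $f$ is H\"older continuous, then $|\nabla u|^{(3p-5)/2}|\nabla^2u|$ is bounded on $Y\cap\Omega'$, and $u\in C^{1,1}_{\rm loc}(\Omega)$ when $p\le5/3$.
\end{theorem}

\begin{theorem}\label{curves}
Let $u$ be a weak solution to \eqref{E} with $f\in L^\infty(\Omega)$. Then $\nu$ extends to a locally $C^{0,1/3}$ vector field on $\overline Y\cap\Omega$. For every $s\in\R$, the sets $\Omega\cap\partial\{u>s\}$ and $\Omega\cap\partial\{u<s\}$ are locally $C^{1,1/2}$ graphs with normal $\nu$, with bounds independent of $s$.
\end{theorem}

The boundary of a component of the interior of the facet, on which $u=s$, lies in the union of these two curves. They are tangent wherever they meet.

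\begin{theorem}\label{parabolic}
Let $u$ be a weak solution to \eqref{P} with $f\in L^\infty(\Omega_T)$.
\begin{enumerate}
\item[\rm(i)] Suppose that $\partial_tu\in L^\infty_{\rm loc}(\Omega_T)$. Then, for every $\alpha\in(0,1)$ with $\alpha\le\alpha_p$, the gradient $\nabla u$ is locally H\"older continuous with exponent $\alpha$ in space and $\alpha/(1+\alpha)$ in time. Theorem \ref{curves} holds for every $u(\cdot,t)$, locally uniformly in $t\in(0,T)$.
\item[\rm(ii)] Suppose that $\partial_tf\in L^\infty(\Omega_T)$ and $u-u_0\in L^p(0,T;W_0^{1,p}(\Omega))$ for some $u_0\in W^{1,p}(\Omega)$. If $p>2$, suppose also that $u(\cdot,0)=u_0$ and that $u_0$ solves \eqref{E} with some bounded force, for instance $u_0=0$. Then $\partial_tu\in L^\infty_{\rm loc}(\Omega_T)$.
\end{enumerate}
\end{theorem}

This covers the no-slip Bingham flow with any initial velocity in $L^2$ and any Lipschitz pressure drop. We do not know whether the hypothesis of (i) holds for all local weak solutions with smooth $f$, and we make no claim in higher dimensions.

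\begin{proposition}\label{example}
For every $p\in(1,\infty)$ there are a weak solution to \eqref{E} with $f=0$, a point $x_0$ of its facet, and points $x_j\in Y$ tending to $x_0$, such that
\[
|\nabla u(x_j)|\ge c|x_j-x_0|^{\alpha_p},\qquad|\nu(x_j)-\nu(x_0)|\ge c|x_j-x_0|^{1/3}.
\]
Near $x_0$, the curve $\partial\{u>0\}$ is not $C^{1,\alpha}$ for any $\alpha>1/2$.
\end{proposition}

So the exponents $\alpha_p$, $1/3$ and $1/2$ are optimal. The restriction $\alpha<1$ for bounded $f$ is also necessary, because $u=x_2+x_1x_2\log|x|$ solves \eqref{E} near the origin with a bounded force.

Section \ref{S2} states two key propositions and deduces Theorems \ref{main}--\ref{parabolic} from them. The first proposition is proved in Section \ref{S3}, and the second in Sections \ref{S4}--\ref{S5}. Section \ref{S6} proves Proposition \ref{example}.

\section{Rescaled problems}\label{S2}
In Sections \ref{S21}--\ref{S22} and \ref{S3}--\ref{S5}, the function $u$ is a weak solution to \eqref{E} in $B_5$ with
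\begin{equation}\label{small}
|f|\le1\quad\text{and}\quad m=|\nabla u|^{p-1}\le m_0\quad\text{in }B_5,
\end{equation}
where $m_0=m_0(p)\in(0,1)$ will be chosen small. The equation is locally uniformly elliptic in $Y$, so $u\in W^{2,q}_{\rm loc}(Y)$ for all $q<\infty$. The symmetry of $\nabla^2u$ and the equation read
\begin{equation}\label{system}
m_\tau=(p-1)m\,\theta_\nu,\qquad m_\nu+(1+m)\theta_\tau=-f\qquad\text{a.e. in }Y.
\end{equation}

\subsection{Rescaling and some basic estimates}\label{S21}
For a unit vector $n$, $\kappa\in(0,1]$ and $\ell>0$, define the ellipse
\[
E(x,n;\kappa,\ell)\coloneqq\{x+\ell(y_1n^\perp+\kappa y_2n):y\in B_1\}.
\]
We write $\frac12E$ for the same ellipse with $\ell$ halved. Given $x\in Y\cap B_4$ and $\ell\in(0,1]$, put $\kappa\coloneqq\sqrt{m(x)}$ and
\[
L_xy\coloneqq y_1\tau(x)+\kappa y_2\nu(x),\qquad\Phi(y)\coloneqq x+\ell L_xy,\qquad
u_{x,\ell}\coloneqq\frac{u\circ\Phi-u(x)}{\kappa\ell|\nabla u(x)|}.
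\]
Let $\xi\coloneqq\nabla u_{x,\ell}$, so that $\xi(0)=\e$. Set
\[
|\xi|_\kappa\coloneqq(\kappa^2\xi_1^2+\xi_2^2)^{1/2},\qquad
F_\kappa(\xi)\coloneqq\frac{\xi_1^2}{|\xi|_\kappa+\xi_2}+\frac{|\xi|_\kappa^p}{p}.
\]
The first term of $F_\kappa$ equals $(|\xi|_\kappa-\xi_2)/\kappa^2$. Where $\xi_2>0$ we have
\begin{equation}\label{frame}
\begin{aligned}
\nabla u\circ\Phi&=|\nabla u(x)|\,\bigl(\kappa\xi_1\tau(x)+\xi_2\nu(x)\bigr),\\
\sigma\circ\Phi&=\nu(x)+\kappa\,\partial_1F_\kappa(\xi)\,\tau(x)+\kappa^2\partial_2F_\kappa(\xi)\,\nu(x),
\end{aligned}
\end{equation}
and hence
\begin{equation}\label{rescaled}
-\divx\nabla F_\kappa(\xi)=\hat f\coloneqq(\ell/\kappa)\,f\circ\Phi .
\end{equation}

The function $F_\kappa(\xi)$ is smooth in $(\kappa,\xi)\in[0,1]\times\overline{B_{1/2}(\e)}$, and $\nabla^2F_\kappa(\e)=\operatorname{diag}(1+\kappa^2,p-1)$. We fix $\varepsilon=\varepsilon(p)\le1/16$ so small that two properties hold. First, $F_\kappa$ agrees on $B_{4\varepsilon}(\e)$ with a uniformly convex function $\tilde F_\kappa$ on $\R^2$ whose derivatives of each order at least two are bounded, uniformly in $\kappa$. To obtain it, cut off the remainder of the second-order Taylor expansion at $\e$. Second,
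\begin{equation}\label{near}
\tfrac34\kappa^2\le m\circ\Phi\le\tfrac43\kappa^2\quad\text{and}\quad|\nu\circ\Phi-\nu(x)|\le\kappa\qquad\text{where }|\xi-\e|\le4\varepsilon .
\end{equation}

\begin{definition}
For $x\in Y\cap B_4$, the \emph{regularity scale} $r(x)$ is the largest $\ell\in(0,1]$ such that $|\nabla u_{x,\ell}-\e|\le\varepsilon$ in $B_1$.
\end{definition}

It is well defined because $\nabla u$ is continuous, and every $\ell\le r(x)$ has the same property.

We next introduce the second-order quantities. For a vector $\zeta\ne0$ and a symmetric matrix $M$, compute $m,\nu,\tau$ from $\zeta$ as from a gradient, and put
\begin{equation}\label{AB}
\begin{gathered}
k_1\coloneqq\frac{M\tau\cdot\tau}{|\zeta|},\qquad k_2\coloneqq\frac{M\tau\cdot\nu}{|\zeta|},\qquad
\D\coloneqq(1+m)k_1^2+(p-1)mk_2^2,\\
\A\coloneqq\frac{(1+m)k_1}{\D},\qquad\B\coloneqq\frac{k_2}{\D},\qquad\text{so that}\quad
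\frac1\D=\frac{\A^2}{1+m}+(p-1)m\B^2 .
\end{gathered}
\end{equation}
For the gradient and Hessian of a function, $k_1=\theta_\tau$ and $k_2=\theta_\nu$. Under the rescaling, $(\zeta,M)$ becomes $(\xi,\hat M)$ with $\hat M=\ell L_x^TML_x/(\kappa|\nabla u(x)|)$, and
\begin{equation}\label{khat}
\begin{gathered}
\hat k\coloneqq\Bigl(\frac\ell\kappa k_1,\ \ell k_2\Bigr)=|\xi|_\kappa^{-3}\bigl(\hat M\xi^\perp\cdot\xi^\perp,\ -\hat M\xi^\perp\cdot(\kappa^2\xi_1,\xi_2)\bigr),\\
\hat\D\coloneqq\frac{\ell^2}{\kappa^2}\D,\qquad
\Bigl(\frac\A\kappa,\B\Bigr)=\frac{\ell}{\kappa^2}\,\frac{\bigl((1+m)\hat k_1,\hat k_2\bigr)}{\hat\D}.
\end{gathered}
\end{equation}
For $|\xi-\e|\le4\varepsilon$, the numbers $\hat\D$, $|\hat k|^2$ and $|\hat M\xi^\perp|^2$ are comparable. By ellipticity, the Hessian of a solution to \eqref{rescaled} then satisfies
\begin{equation}\label{hess}
|\hat M|\le C(|\hat k|+|\hat f|).
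\end{equation}

The Hessian of $u$ may be unbounded, so we use the average
\[
M(z)\coloneqq\fint_{B_{m(z)^2}(z)}\nabla^2u\qquad(z\in Y\cap B_4).
\]
It is defined by the divergence theorem as a boundary integral of $\nabla u$, and is therefore continuous in $z$. The quantities $\A,\B,\D$ \emph{of $u$} are always computed from the pair $(\nabla u(z),M(z))$.

\begin{lemma}\label{compare}
Let $x\in Y\cap B_3$, $\ell\le\min\{r(x),m(x)\}$ and $\hat u\coloneqq u_{x,\ell}$. Then $\|\hat u\|_{C^{1,\alpha}(B_{1/2})}\le C(p,\alpha)$ for every $\alpha<1$. If $m_0$ is small, there is a solution $\hat U$ to $\divx\nabla F_\kappa(\nabla\hat U)=0$ in $B_{1/2}$ such that, on this disc,
\[
|\nabla\hat U-\e|\le2\varepsilon,\qquad\|\hat U\|_{C^6}\le C,\qquad\|\hat u-\hat U\|_{C^1}\le C\kappa .
\]
If also $\ell\ge m(x)^{5/4}$, then the rescaled form $\hat M$ of $M\circ\Phi$ satisfies
\begin{equation}\label{Mclose}
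|\hat M-\nabla^2\hat U|\le Cm(x)^{1/4}\quad\text{in }B_{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|\hat f|\le\kappa$. Let $\hat U\in\hat u+W^{1,2}_0(B_1)$ solve $\divx\nabla\tilde F_\kappa(\nabla\hat U)=0$. Uniform convexity gives $\|\hat u-\hat U\|_{W^{1,2}(B_1)}\le C\kappa$. By the interior theory of uniformly elliptic equations, $\hat U$ is bounded in $C^6(B_{3/4})$ and $\hat u$ is bounded in $W^{2,q}(B_{3/4})$ for each $q<\infty$. The difference $\phi\coloneqq\hat u-\hat U$ solves
\[
\partial_{ij}\tilde F_\kappa(\nabla\hat u)\,\partial_{ij}\phi+\bigl(\partial_{ij}\tilde F_\kappa(\nabla\hat u)-\partial_{ij}\tilde F_\kappa(\nabla\hat U)\bigr)\partial_{ij}\hat U=-\hat f .
\]
This is a linear equation for $\phi$ with H\"older leading coefficients and bounded first-order coefficients. By \cite[Theorem 9.11]{GT}, $\|\phi\|_{W^{2,6}(B_{1/2})}\le C\kappa$. This gives all the claims except \eqref{Mclose}.

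The matrix $\hat M(y)$ is the average of $\nabla^2\hat u$ over an ellipse centered at $y$, of diameter at most $Cm(x)^{1/4}$ and area at least $c\,m(x)^{3/2}$. By H\"older's inequality, the average of $|\nabla^2\phi|$ there is at most $C\kappa\,m(x)^{-1/4}$. Since $\nabla^2\hat U$ is Lipschitz, \eqref{Mclose} follows.
\end{proof}

\subsection{A priori estimates for the regularity scale}\label{S22}
The central estimate of the paper is the following.

\begin{theorem}\label{key}
There are $m_0,c_0\in(0,1)$, depending only on $p$, such that \eqref{small} implies $r(x)\ge c_0m(x)$ for all $x\in Y\cap B_1$.
\end{theorem}

We prove it by descending through the values of $m$. Say that $H(x,\kappa,\ell)$ holds if $\kappa\le1/8$, $0<\ell\le\kappa^2$, $B_\ell(x)\subset B_4$, and
\[
r(z)\ge\ell\quad\text{for every }z\in B_\ell(x)\text{ with }m(z)=\kappa^2 .
\]
In this condition $\kappa$ is a free parameter. Note that $H(x,\kappa,\ell)$ implies $H(x',\kappa,\ell')$ when $|x'-x|+\ell'\le\ell$. The first proposition passes from one value of $m$ to smaller ones, with the loss of a constant.

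\begin{proposition}\label{crude}
Assume $H(x,\kappa,\ell)$.
\begin{enumerate}
\item[\rm(i)] If $\kappa^2/128\le m(x)\le\kappa^2/4$, then $r(x)\ge c\ell$.
\item[\rm(ii)] If $0<m(x)\le\kappa^2/16$, then $m\le\kappa^2$ and $|\nu-\nu(x)|\le C\kappa$ in $Y\cap E(x,\nu(x);\kappa,c\ell)$.
\end{enumerate}
\end{proposition}

The second proposition shows that these losses do not accumulate. For $\delta\in(0,1]$ put $d_\delta(x)\coloneqq\delta+(|x|-1)_+^2$; the function $\sqrt{d_\delta}$ is $1$-Lipschitz. For a small exponent $\beta\in(0,1/8)$, consider the hypothesis
\begin{equation}\label{I}
r(x)\ge m(x)^{1+\beta}\quad\text{for all }x\in B_4\text{ with }m(x)\ge d_\delta(x).
\end{equation}

\begin{proposition}\label{minimum}
There is $\beta=\beta(p)$ such that, if $m_0$ is small enough, \eqref{I} implies
\[
W\coloneqq|\B|+m^{2\beta-1}\A^2+\frac{d_\delta}{16m}-m^\beta\ge1\quad\text{in }Y\cap B_2 .
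\]
Here $W\coloneqq\infty$ where $\D=0$, and the smallness of $m_0$ does not depend on $\delta$.
\end{proposition}

We record two consequences of \eqref{I}. Let $m(x)\ge d_\delta(x)/32$, so that $|x|\le3/2$ for small $m_0$. If $128m(x)\le\lambda^2\le1/64$, then $\sqrt{d_\delta}\le\lambda/2+\lambda^2\le\lambda$ in $B_{\lambda^2}(x)$. Therefore
\begin{equation}\label{Hlarge}
H(x,\lambda,\lambda^{2+2\beta})\quad\text{holds whenever }128m(x)\le\lambda^2\le1/64 .
\end{equation}
Proposition \ref{crude}(i) then gives $c_1=c_1(p)\in(0,1)$ with
\begin{equation}\label{lx}
r(x)\ge\ell_x\coloneqq c_1m(x)^{1+\beta}.
\end{equation}
For small $m_0$ we have $\ell_x\ge m(x)^{5/4}$, so all of Lemma \ref{compare} applies with $\ell=\ell_x$.

\begin{proof}[Proof of Theorem \ref{key}]
We claim that \eqref{I} implies
\begin{equation}\label{improved}
r(x)\ge c_0m(x)\quad\text{whenever }m(x)\ge d_\delta(x)/2,
\end{equation}
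with $c_0=c_0(p)$. This suffices. Indeed, \eqref{I} is vacuous for $\delta=1$. If $m_0^\beta\le c_0$, then \eqref{improved} gives \eqref{I} with $\delta/2$ in place of $\delta$. So \eqref{improved} holds for every $\delta=2^{-j}$.

Where $m\ge d_\delta/8$, Proposition \ref{minimum} gives $\D=0$ or $|\B|+m^{2\beta-1}\A^2\ge1/2$. In either case $\D\le C/m$, by \eqref{AB}. Let $m(z)\ge d_\delta(z)/4$. By \eqref{near}, we have $m\ge d_\delta/8$ throughout the ellipse of length $\ell_z$ at $z$. In the rescaling at $z$, this gives $|\hat k|\le C\ell_z/m(z)$ for the averaged Hessian. By \eqref{Mclose} and \eqref{hess}, the same bound holds for $|\nabla^2\hat U|$ in $B_{1/4}$. Hence
\begin{equation}\label{osc}
\osc_{B_{1/4}}\nabla u_{z,\ell_z}\le C\ell_z/m(z).
\end{equation}

Now let $m(x)\ge d_\delta(x)/2$. We may assume $\ell\coloneqq r(x)<m(x)$, and we know $\ell\ge\ell_x$. Take $y\in\overline{B_1}$ and $z=\Phi(y)$. By \eqref{near}, $m(z)\ge d_\delta(z)/4$, the lengths $\ell_z$ and $\ell_x$ are comparable, and $L_x^{-1}L_z$ is bounded together with its inverse. So \eqref{osc} shows that $\nabla u_{x,\ell}$ oscillates by at most $C\ell_x/m(x)$ on $B_{c\ell_x/\ell}(y)$. Covering a radius of $B_1$ by $C\ell/\ell_x$ such discs, we obtain
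\[
\max_{\overline{B_1}}|\nabla u_{x,\ell}-\e|\le C\ell/m(x).
\]
The left-hand side equals $\varepsilon$ by the maximality of $r(x)$. This proves \eqref{improved}.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{main}]
For $x_0\in\Omega'$, the function $u(x_0+Rx)/R$ solves \eqref{E} with force $Rf(x_0+Rx)$. By Theorem \ref{known}, we can choose $R$, depending only on the data, so that this force is bounded by one and one of two cases occurs in $B_5$. Either \eqref{small} holds, or the gradient stays in a disc $B_{|\zeta|/2}(\zeta)$ with $|\zeta|^{p-1}\ge m_0$. In the second case the equation is uniformly elliptic, and Theorems \ref{main} and \ref{curves} follow from the classical theory. So we assume \eqref{small}.

Let $x,z\in B_1$ with $v\coloneqq|\nabla u(x)|\ge|\nabla u(z)|$ and $v>0$. By Theorem \ref{key}, Lemma \ref{compare} applies with $\ell=c_0m(x)$. The ellipse $\Phi(B_{1/2})$ contains $B_\rho(x)$, where $\rho\coloneqq\frac12c_0v^{1/\alpha_p}$. If $|z-x|<\rho$, that lemma and \eqref{frame} give, for every $\alpha<1$,
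\begin{equation}\label{holder}
|\nabla u(z)-\nabla u(x)|\le C(p,\alpha)\,v\Bigl(\frac{|z-x|}\rho\Bigr)^\alpha\le C(p,\alpha)\,v^{1-\alpha/\alpha_p}|z-x|^\alpha .
\end{equation}
If $|z-x|\ge\rho$, the same bound holds because the left-hand side is at most $2v$. This proves the first assertion.

If $f$ is H\"older continuous, then $\hat f$ has a uniformly bounded H\"older norm. Schauder's estimate then gives \eqref{holder} with $\alpha=1$ and a constant depending also on $f$. Since $1-1/\alpha_p=(5-3p)/2$, the remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
We again assume \eqref{small}. We claim that, for $x\in Y\cap B_{1/2}$ and $0<\lambda\le1/8$,
\begin{equation}\label{direction}
|\nu-\nu(x)|\le C\lambda\quad\text{in }Y\cap E(x,\nu(x);\lambda,c\lambda^2).
\end{equation}
Theorem \ref{key} gives $H(x,\lambda,c_0\lambda^2)$. If $\lambda^2\ge16m(x)$, the claim is therefore Proposition \ref{crude}(ii). Otherwise we rescale with $\ell=c_0m(x)$. For small $c$, the ellipse in \eqref{direction} lies in $\Phi(B_t)$ with $t=\lambda^2/(32\kappa^2)<1/2$. There $|\nu\circ\Phi-\nu(x)|\le C\kappa|\xi_1|\le C\kappa\sqrt t\le C\lambda$, by Lemma \ref{compare} with $\alpha=1/2$.

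The ellipse in \eqref{direction} contains $B_{c\lambda^3}(x)$. So $\nu$ is $C^{0,1/3}$ and extends to $\overline Y$, and \eqref{direction} remains true for $x\in\overline Y\cap B_{1/2}$.

Let $\Gamma\coloneqq\partial\{u>s\}\subset\overline Y$ and $x\in\Gamma\cap B_{1/2}$. In the ellipse in \eqref{direction}, the function $u$ is non-decreasing in every unit direction $n$ with $n\cdot\nu(x)\ge C\lambda$. With a fixed small $\lambda$, this shows that $\Gamma$ is a Lipschitz graph in a neighborhood of $x$ of uniform size. For any $\lambda$, it shows that $|(z-x)\cdot\nu(x)|\le C\lambda|z-x|$ for all $z\in\Gamma$ in the ellipse.

For $z\in\Gamma$ near $x$, put $a\coloneqq|(z-x)\cdot\tau(x)|$ and $b\coloneqq|(z-x)\cdot\nu(x)|$. The choice $\lambda=C(a^{1/2}+b^{1/3})$ puts $z$ in the ellipse. Hence $b\le C(a^{1/2}+b^{1/3})(a+b)$, which gives $b\le Ca^{3/2}$. A Lipschitz graph with this property at each point is $C^{1,1/2}$. The same argument applies to $-u$.
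\end{proof}

\begin{proof}[Proof of Theorem \ref{parabolic}]
In this proof, constants may depend on $u$ and the data.

(i) For a.e.\ $t$, the function $u(\cdot,t)$ solves \eqref{E} with the locally bounded force $f-\partial_tu$. By Theorem \ref{known}, $\nabla u$ is continuous in $\Omega_T$. Taking weak$^*$ limits of the forces and of the fields $Z$, we see that every time slice solves \eqref{E} locally, with the same bound on the force. So Theorems \ref{main} and \ref{curves} apply, locally uniformly in $t$. The estimate in time follows by interpolating between $|u(\cdot,t)-u(\cdot,t')|\le C|t-t'|$ and the spatial $C^{1,\alpha}$ bound.

(ii) Fix $h>0$ and a sign, and put $w\coloneqq\pm(u(\cdot,t+h)-u(\cdot,t))-ht\|\partial_tf\|_{L^\infty}$. For $k\ge0$, the function $(w-k)_+$ vanishes on the lateral boundary. Testing the difference of the equations with it gives
\begin{equation}\label{time}
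\frac12\frac d{dt}\int_\Omega(w-k)_+^2\,dx+\int_{\{w>k\}}\bigl(\sigma(t+h)-\sigma(t)\bigr)\cdot\bigl(\nabla u(t+h)-\nabla u(t)\bigr)dx\le0,
\end{equation}
where the second integrand is non-negative. If $p>2$, the same test applied to $\pm(u-u_0)-Ct$ gives $|u(\cdot,h)-u_0|\le Ch$. Then \eqref{time} with $k=Ch$ gives $w\le Ch$.

Let $p\le2$. Starting at an arbitrarily small positive time, we may assume $u(\cdot,0)\in u_0+W^{1,p}_0(\Omega)$. By monotonicity, $u$ coincides with the forced $L^2$-subgradient flow of $\int(|\nabla u|+|\nabla u|^p/p)$. Hence $\partial_tu\in L^2(\Omega_T)$ and $\nabla u\in L^\infty(0,T;L^p)$ by \cite[Theorem 3.6]{Br2}. The second integrand in \eqref{time} is at least $c(|\nabla u(t+h)|+|\nabla u(t)|)^{p-2}|\nabla w|^2$. H\"older's inequality and the embedding $W_0^{1,p}\subset L^{2p}$ then give
\[
\frac d{dt}\|(w-k)_+\|_{L^2}^2+c\|(w-k)_+\|_{L^{2p}}^2\le0\quad\text{for all }k\ge0 .
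\]
We have $L^\infty_tL^2_x\cap L^2_tL^{2p}_x\subset L^{4-2/p}_{x,t}$ and $4-2/p>2$. So De Giorgi's iteration, with cut-offs in time only, yields $\sup_{t>t_0}w\le C(t_0)\|w_+\|_{L^2(\Omega_{T-h})}\le C(t_0)h$ for each $t_0>0$. In both cases we conclude by dividing by $h$ and letting $h\to0$.
\end{proof}

\section{Basic estimates near the facet}\label{S3}
This section proves Proposition \ref{crude}.

\subsection{Stream functions and flat ellipses}
We first continue a level curve into the set where the gradient may vanish.

\begin{lemma}\label{stream}
Let $x\in Y$ and $B_\ell(x)\subset B_4$. There are a Lipschitz function $\psi$ on $B_\ell(x)$ and a $1$-Lipschitz curve $\gamma\colon[-\ell/2,\ell/2]\to B_\ell(x)$ such that $\gamma(0)=x$, $u\circ\gamma$ is constant, and
\[
|\nabla\psi-\sigma^\perp|\le\ell\ \text{ a.e.},\qquad\psi(\gamma(t'))-\psi(\gamma(t))\ge(1-\ell)(t'-t)\ \text{ for }t<t'.
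\]
\end{lemma}

\begin{proof}
Translate so that $x=0$, and let $u_j,\sigma_j,f_j$ be mollifications. Put $G_j(z)\coloneqq(\int_0^{z_1}f_j(t,z_2)\,dt,\,0)$. Then $|G_j|\le\ell$ and $\divx(\sigma_j+G_j)=0$ in $B_\ell$. So $(\sigma_j+G_j)^\perp=\nabla\psi_j$ for uniformly Lipschitz functions $\psi_j$ with $\psi_j(0)=0$.

Where $\nabla u_j\ne0$, let $\nu_j\coloneqq\nabla u_j/|\nabla u_j|$ and $g_j\coloneqq(1-\sigma_j\cdot\nu_j)_+$. Since $\sigma\cdot\nabla u\ge|\nabla u|$, there are positive numbers $\eta_j\to0$ with $\int_{B_\ell}g_j|\nabla u_j|\le\eta_j^2$. By the coarea formula and Sard's theorem, $u_j$ has a regular value $s_j$ with
\[
|s_j-u_j(0)|\le\eta_j,\qquad\int_{B_\ell\cap\{u_j=s_j\}}g_j\,d\mathcal H^1\le\eta_j .
\]
Since $\nabla u(0)\ne0$, there are points $x_j\to0$ with $u_j(x_j)=s_j$. Solve $\gamma_j'=\nu_j(\gamma_j)^\perp$, $\gamma_j(0)=x_j$, on $[-\ell/2,\ell/2]$. If $\gamma_j$ is periodic, its period is bounded below independently of $j$, because $\nu_j$ is nearly constant in a fixed neighborhood of $0$. Hence $\int g_j(\gamma_j)\,dt\to0$. Finally, $(\psi_j\circ\gamma_j)'\ge1-\ell-g_j(\gamma_j)$. The lemma follows from the Arzel\`a--Ascoli theorem.
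\end{proof}

We call an ellipse $E=E(x,n;\kappa,\ell)$ \emph{flat} if
\[
\fint_E|\sigma-n|^2\le C_0\kappa^2,
\]
where $C_0\ge9$ is the absolute constant produced by the next proof. By \eqref{near}, the ellipse $E(x,\nu(x);\sqrt{m(x)},\ell)$ is flat for every $\ell\le r(x)$.

\begin{lemma}\label{flat}
Assume $H(x,\kappa,\ell)$ and $0<m(x)\le\kappa^2/4$. Then there is a unit vector $n$ such that $E=E(x,n;\kappa,\ell/256)$ is flat and $m<\kappa^2$ in $E$.
\end{lemma}

\begin{proof}
Take $\psi$ and $\gamma$ from Lemma \ref{stream}. Let $\mathcal T$ be the open $\kappa\ell/8$-neighborhood of $\gamma([-\ell/8,\ell/8])$.

Suppose that $m(z)=\kappa^2$ for some $z\in\mathcal T$. Then $r(z)\ge\ell$, so $|u_{z,\ell}(y)-y_2|\le1/16$ in $\overline{B_1}$. In the rescaled coordinates at $z$, some point $\gamma(t)$ with $|t|\le\ell/8$ lies in $B_{1/8}$. As we follow $\gamma$ from there to $x$, we have $|y_1|\le1/4$. Since $u$ is constant on $\gamma$, we also have $|y_2|\le1/4$ as long as the curve stays in $\overline{B_1}$. So it never leaves $B_1$, and \eqref{near} gives $m(x)\ge3\kappa^2/4$, a contradiction. Since $\mathcal T$ is connected, we conclude that $m<\kappa^2$ and $|\nabla\psi|\le1+2\kappa^2$ in $\mathcal T$.

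Put $L\coloneqq\ell/128$ and $P\coloneqq\gamma(-L)$. If $t\in(-L,L]$ and the segment $[P,\gamma(t)]$ lies in $\mathcal T$, then
\[
(1-\kappa^2)(t+L)\le\psi(\gamma(t))-\psi(P)\le(1+2\kappa^2)|\gamma(t)-P| .
\]
So $|\gamma(t)-P|\ge(1-3\kappa^2)(t+L)$. The arc $\gamma([-L,t])$ has length at most $t+L$, so it stays within $3\kappa L$ of the line through its endpoints. Every point of the segment is the orthogonal projection of a point of the arc, and is therefore within $3\kappa L$ of the arc. As $\mathcal T$ has radius $16\kappa L$, continuity in $t$ shows that these conclusions hold up to $t=L$.

Put $P'\coloneqq\gamma(L)$ and define $n$ by $n^\perp=(P'-P)/|P'-P|$. The $8\kappa L$-neighborhood of $[P,P']$ is convex and lies in $\mathcal T$. Each $z\in E$ is within $4\kappa L$ of this segment, and its projection is at distance at least $L/3$ from both ends. Comparing $\psi(z)$ with $\psi(P)$ and $\psi(P')$ gives
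\[
\psi(P')-(P'-z)\cdot n^\perp-C\kappa^2\ell\le\psi(z)\le\psi(P)+(z-P)\cdot n^\perp+C\kappa^2\ell .
\]
Also $\psi(P')-\psi(P)\ge(1-\kappa^2)|P'-P|$. Hence $\psi(z)-z\cdot n^\perp$ oscillates by at most $C\kappa^2\ell$ on $E$. Integrating along chords parallel to $n^\perp$, we get $\fint_E\sigma\cdot n\ge1-C\kappa^2$. Since $|\sigma|\le1+\kappa^2$ in $E$, this proves flatness.
\end{proof}

\begin{lemma}\label{overlap}
Let $E=E(x,n;\kappa,\ell)$ and $E'=E(x',n';\kappa',\ell')$ be flat, with $x'\in\frac12E$ and $\kappa'/\kappa,\ \ell'/\ell\in[1/K,K]$. Then $|n-n'|\le C(K)\kappa$.
\end{lemma}

\begin{proof}
We may assume $\vartheta\coloneqq|n-n'|\ge\kappa$. Then $E\cap E'$ contains a rectangle centered at $x'$, with sides $c(K)\kappa\ell/\vartheta$ along $n^\perp$ and $c(K)\kappa\ell$ along $n$. Integrating $\vartheta^2\le2|\sigma-n|^2+2|\sigma-n'|^2$ over it gives $\vartheta\kappa^2\ell^2\le C(K)\kappa^3\ell^2$.
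\end{proof}

\subsection{Energy estimates}
\begin{lemma}\label{cacc}
Let $\eta\in C_c^1(B_5)$, and suppose that $m\le\kappa^2\le1$ on its support. Then
\[
\int_{\{m\ge\kappa^2/256\}}\eta^2(\theta_\tau^2+\kappa^2\theta_\nu^2)\le C\int_Y(\kappa^2\eta_\tau^2+\kappa^4\eta_\nu^2+\eta^2).
\]
\end{lemma}

\begin{proof}
Put $g\coloneqq(m-\kappa^2/512)_+$. The field $\nabla\theta$ is well defined and curl-free in $Y$, and $\eta^2g^2$ has compact support in $Y$. So $\int\nabla(\eta^2g^2)\cdot(\nabla\theta)^\perp=0$. By \eqref{system}, this says
\[
\int\eta^2g\,\bigl[(1+m)\theta_\tau^2+(p-1)m\theta_\nu^2+f\theta_\tau\bigr]=\int\eta g^2(\eta_\nu\theta_\tau-\eta_\tau\theta_\nu).
\]
The estimate follows from Young's inequality, since $\kappa^2/512\le m\le\kappa^2$ where $\eta g\ne0$.
\end{proof}

The next lemma uses the equation only where the rescaled gradient is near $\e$.

\begin{lemma}\label{epsreg}
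Let $\xi\in C(B_4;\R^2)$ with $\xi(0)=\e$, and put $G\coloneqq\{|\xi-\e|<4\varepsilon\}$. Suppose that $\xi\in W^{1,2}(G)$ and
\[
|\nabla\xi|^2\le-K\det\nabla\xi+\omega^2\ \text{ a.e. in }G,\qquad\int_G|\nabla\xi|^2\le\omega^2 .
\]
If $\omega$ is small in terms of $\varepsilon$, then $|\xi-\e|\le\varepsilon$ in $B_2$.
\end{lemma}

\begin{proof}
The function $g\coloneqq\min\{|\xi-\e|,2\varepsilon\}$ has Dirichlet integral at most $\omega^2$. So for some $\rho\in(2,3)$, its oscillation on $\partial B_\rho$ is at most $C\omega\le\varepsilon/8$. If the conclusion fails, $g$ takes both values $0$ and $\varepsilon$ in $B_2$. One of them is at distance more than $\varepsilon/4$ from $g(\partial B_\rho)$. Hence there is $\xi_*\in\xi(B_2)$ with $|\xi_*-\e|\le\varepsilon$ and $|\xi-\xi_*|>\varepsilon/4$ on $\partial B_\rho$.

For $t\le\varepsilon/4$, the set $G_t\coloneqq B_\rho\cap\{|\xi-\xi_*|<t\}$ is compactly contained in $G\cap B_\rho$. The degree formula gives $\int_{G_t}\det\nabla\xi=\pi t^2j$, with an integer $j$ independent of $t$. Taking $t=\varepsilon/4$ shows that $j=0$ for small $\omega$. Thus $\int_{G_t}|\nabla\xi|^2\le\omega^2|G_t|$ for all these $t$.

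Put $w\coloneqq(\varepsilon/4-|\xi-\xi_*|)_+\in W_0^{1,2}(B_\rho)$. For $0\le k<k'$, Sobolev's inequality gives
\[
(k'-k)\,|\{w>k'\}|^{1/2}\le C\int_{\{w>k\}}|\nabla w|\le C\omega\,|\{w>k\}| .
\]
By Stampacchia's lemma \cite[Chapter II, Lemma B.1]{KS}, $\sup w\le C\omega$. But $\sup w=\varepsilon/4$, a contradiction for small $\omega$.
\end{proof}

\subsection{Proof of Proposition \ref{crude}}
\begin{proof}[Proof of (i)]
For each $t\le\ell$, Lemma \ref{flat} gives a flat ellipse $E_t=E(x,n_t;\kappa,t/256)$ in which $m<\kappa^2$. Applying Lemma \ref{overlap} along dyadic scales, we get
\begin{equation}\label{log}
|n_t-n_{t'}|\le C\kappa\log(2t/t')\quad\text{for }t'\le t .
\end{equation}
Hence there is an absolute constant $q\in(0,1)$ such that $E_{qt}\subset\frac12E_t$.

Let $J$ be a large integer and $t_j\coloneqq q^j\ell/J$. Choose $\eta_j\in C_c^1(E_{t_j};[0,1])$, equal to one on $\frac12E_{t_j}$, with $|\nabla\eta_j\cdot n_{t_j}^\perp|\le C/t_j$ and $|\nabla\eta_j|\le C/(\kappa t_j)$. On $Y$ we then have $|\partial_\tau\eta_j|\le C(1+|\sigma-n_{t_j}|/\kappa)/t_j$. So flatness gives
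\[
\int_Y\bigl(\kappa^2|\partial_\tau\eta_j|^2+\kappa^4|\partial_\nu\eta_j|^2\bigr)\le C\kappa^3 .
\]
The sets $\{\nabla\eta_j\ne0\}$ are disjoint, and $|E_{t_0}|\le\kappa^5/J^2$. Lemma \ref{cacc} with $\eta=J^{-1}\sum_{j=0}^{J-1}\eta_j$ therefore yields
\begin{equation}\label{energy}
\int_{E_{t_J}\cap\{m\ge\kappa^2/256\}}(\theta_\tau^2+\kappa^2\theta_\nu^2+f^2)\le C\kappa^3/J .
\end{equation}

Suppose that $r\coloneqq r(x)\le c't_J$, where $c'$ is small. Lemma \ref{overlap} gives $|\nu(x)-n_r|\le C\kappa$. By \eqref{log}, we can fix $c'$ so that $E(x,\nu(x);\sqrt{m(x)},4r)\subset E_{t_J}$. Let $\xi\coloneqq\nabla u_{x,r}$ on $B_4$, and let $G$ be as in Lemma \ref{epsreg}. By \eqref{near}, \eqref{hess} and a change of variables, \eqref{energy} gives $\int_G|\nabla\xi|^2\le C/J$. Also $|\hat f|\le C/J$. Since \eqref{rescaled} is uniformly elliptic in $G$ and the dimension is two, $|\nabla\xi|^2\le-K\det\nabla\xi+C\hat f^2$ there, with $K=K(p)$.

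For large $J=J(p)$, Lemma \ref{epsreg} now gives $r(x)\ge2r$, which is absurd. Hence $r(x)>c't_J=c\ell$.
\end{proof}

\begin{proof}[Proof of (ii)]
By (i), there is $c_2\in(0,1/4]$ such that $H(x,\kappa,\ell)$ implies $H(x,\kappa/2,c_2\ell)$. So $H(x,\kappa_j,\ell_j)$ holds for all $j\ge0$, where $\kappa_j\coloneqq2^{-j}\kappa$ and $\ell_j\coloneqq c_2^j\ell$.

Assume for the moment only that $0<m(x)\le\kappa^2/4$, and let $J$ be the last index with $m(x)\le\kappa_J^2/4$. For $j\le J$, Lemma \ref{flat} gives flat ellipses $E_j=E(x,n_j;\kappa_j,\ell_j/256)$. By (i), $r(x)\ge c\ell_J$. Lemma \ref{overlap} then gives $|n_j-n_{j+1}|\le C\kappa_j$ and $|n_J-\nu(x)|\le C\kappa_J$. Summing, we find
\begin{equation}\label{nj}
|n_j-\nu(x)|\le C\kappa_j\quad\text{for }0\le j\le J.
\end{equation}

Now let $m(x)\le\kappa^2/16$, so that $J\ge1$. By \eqref{nj}, the ellipse $E\coloneqq E(x,\nu(x);\kappa,c\ell)$ lies in $\frac12E_0\cap E_1$ for small $c$. If $z\in Y\cap E$, then $m(z)\le\kappa^2/4$ and $H(z,\kappa,\ell/2)$ holds. By \eqref{nj} at the point $z$, there is a flat ellipse $E(z,n';\kappa,\ell/512)$ with $|n'-\nu(z)|\le C\kappa$. Lemma \ref{overlap} gives $|n'-n_0|\le C\kappa$. Hence $|\nu(z)-\nu(x)|\le C\kappa$.
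\end{proof}

\section{A minimum principle in the hodograph plane}\label{S4}
We prove Proposition \ref{minimum} by contradiction. Assume \eqref{I}, and suppose that $W<1$ somewhere in $Y\cap B_2$. At such points $d_\delta<32m$, so they lie in a compact subset of $Y\cap B_2$. By \eqref{AB}, $W$ is continuous with values in $(-\infty,\infty]$. It therefore attains its minimum at a point $x_*$, and $W(x_*)<1$. Put
\[
\kappa\coloneqq m(x_*)^{1/2},\qquad h\coloneqq m(x_*)^\beta,\qquad\ell\coloneqq\ell_{x_*}=c_1\kappa^2h,\qquad\rho\coloneqq m(x_*)^{1/16}.
\]

In Sections \ref{S4}--\ref{S5}, the letter $N$ denotes exponents that depend only on $p$, and \emph{not on $\beta$}. Its value may change from line to line, and only finitely many values occur. Since $\rho=h^{1/(16\beta)}$, we can fix $\beta=\beta(p)$ so small that $\sqrt\rho\le h^{3N}$ for all of them. We then take $m_0$ so small that $h$ is below every required constant depending on $p$ and $\beta$. We write $X\simeq X'$ if $|X-X'|\le h^{-N}\rho$.

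\subsection{Hodograph variables}
We rescale at $x_*$ with length $\ell$ and take $\hat U$ from Lemma \ref{compare}. Undoing the rescaling turns $\hat U$ into a smooth solution $U$ of \eqref{E} with $f=0$ and non-vanishing gradient. We mark the quantities computed from $(\nabla U,\nabla^2U)$ with a subscript $U$, and set
\[
w\coloneqq\frac{\theta_U-\theta_U(x_*)}\kappa,\qquad s\coloneqq\frac{m_U}{\kappa^2},\qquad a\coloneqq\frac{\A_U}\kappa,\qquad b\coloneqq\B_U .
\]

Since $W(x_*)<1$, we have $|\B|\le2$ and $h^2\A^2\le2\kappa^2$ at $x_*$. By \eqref{AB} and \eqref{khat}, this gives $\hat\D\ge ch^4$ at $y=0$. By Lemma \ref{compare}, both $\hat\D$ and $\hat\D_U$ are then at least $ch^4$ on $B_{h^3}$.

The pair $(w,s)$ is a smooth function of $\nabla\hat U$, uniformly in $\kappa$. By \eqref{system}, its Jacobian with respect to $y$ has absolute value $\hat\D_U$. By the inverse function theorem, $(w,s)$ maps a neighborhood of $0$ in $B_{h^3}$ diffeomorphically onto a disc $\Delta$ of radius $h^N$. The center $P_0$ of $\Delta$ corresponds to $y=0$, and $P_0\simeq(0,1)$. As functions on $\Delta$, the quantities $y$, $a$ and $b$ have $C^3$-norms at most $h^{-N}$.

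Put $\mu\coloneqq d_\delta(x_*)/(16\kappa^2)\in[0,2]$ and
\[
V\coloneqq|b|+h^2s^{2\beta-1}a^2+\mu s^{-1}-hs^\beta .
\]
The function $d_\delta$ varies by at most $C\kappa^3$ on $\Phi(B_1)$. So Lemma \ref{compare} and \eqref{khat} give $|W\circ\Phi-V|\le h^{-N}\rho^4$. Consequently,
\begin{equation}\label{almost}
V\ge V(P_0)-\rho^3\ \text{ in }\Delta,\qquad|b|\le3\ \text{ and }\ h|a|\le2\ \text{ in }\overline{B_\rho(P_0)}.
\end{equation}

We now derive equations for $a$ and $b$, dropping the subscript $U$ for the moment. Inverting the differential of $x\mapsto(\theta,m)$ with the help of \eqref{system}, we find
\begin{equation}\label{inverse}
\frac{\partial x}{\partial\theta}=\A\tau+(p-1)m\B\nu,\qquad\frac{\partial x}{\partial m}=\B\tau-\frac{\A}{1+m}\nu .
\end{equation}
Since $\partial_\theta\nu=\tau$ and $\partial_\theta\tau=-\nu$, equality of the mixed derivatives gives
\[
\A_m+\frac\A{1+m}=\B_\theta,\qquad\A_\theta+(1+m)\bigl((p-1)m\B_m+p\B\bigr)=0 .
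\]
In the variables $(w,s)$, we may drop the terms carrying a factor $\kappa^2$ and obtain
\begin{equation}\label{ab}
a_s\simeq b_w,\qquad a_w+(p-1)sb_s+pb\simeq0 .
\end{equation}
These relations remain valid after one differentiation. For the operator
\[
\mathcal M\coloneqq\partial_w^2+(p-1)s\,\partial_s^2+(2p-1)\partial_s
\]
we therefore have
\begin{equation}\label{M}
\mathcal Mb\simeq0,\qquad\mathcal Ma\simeq(p-1)a_s,\qquad\mathcal Ms^q=q\bigl((p-1)q+p\bigr)s^{q-1}.
\end{equation}
In particular, $\mathcal Ms^q\le0$ for $-1\le q\le0$.

Radial solutions have $\B=0$. We speak of the \emph{radial case} if $b$ has a zero in $\overline{B_\rho(P_0)}$, and of the \emph{non-radial case} otherwise.

\subsection{Non-radial case}
\begin{lemma}\label{nonradial}
The non-radial case cannot occur.
\end{lemma}

\begin{proof}
Changing the signs of $u$, $f$ and $U$ changes the signs of $a$ and $b$ and preserves $V$. So we may assume $b>0$ in $\overline{B_\rho(P_0)}$. There $V$ has $C^3$-norm at most $h^{-N}$. Apply Taylor's formula at $P_0\pm\rho n$ for unit vectors $n$, and use \eqref{almost}. This gives $\nabla V(P_0)\simeq0$ and $\nabla^2V(P_0)\ge-h^{-N}\rho\,\mathrm{id}$. Hence
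\begin{equation}\label{lower}
\mathcal MV(P_0)\ge-h^2 .
\end{equation}

From $\nabla V\simeq0$, \eqref{almost} and \eqref{ab}, we obtain at $P_0$
\[
|a_s|\le Ch|a_w|+h^2,\qquad|b_s|\le C+Ch|a_s|,\qquad|a_w|\le C+C|b_s| .
\]
For small $h$ it follows that $|a_w|\le C$ and $|a_s|\le Ch$, so $|aa_s|\le C$. By \eqref{M},
\[
\mathcal M(s^{2\beta-1}a^2)\le C\bigl(1+|\nabla a|^2+|aa_s|\bigr)\le C\quad\text{at }P_0 .
\]
Using \eqref{M} for the other three terms of $V$, we get $\mathcal MV(P_0)\le Ch^2-\beta h/2$. This contradicts \eqref{lower} for small $h$.
\end{proof}

\section{Radial case}\label{S5}
We keep the notation of Section \ref{S4}. By Lemma \ref{nonradial}, $b(P_1)=0$ for some $P_1\in\overline{B_\rho(P_0)}$. Let $\bar y\in B_{h^3}$ be the corresponding point, and put $\bar x\coloneqq\Phi(\bar y)$.

\subsection{An osculating radial solution}
We first show that this zero is simple. By \eqref{almost} and the Lipschitz bound for $V$, we have $V\ge V(P_1)-h^{-N}\rho$ in $\Delta$. Evaluate this at $P_1+(0,\sqrt\rho)$ and expand. Since $s^{2\beta-1}$ and $s^{-1}$ are decreasing, we get
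\[
|b_s|+Ch|a_s|\ge\beta h/2-h^{-N}\sqrt\rho\quad\text{at }P_1 .
\]
As $a_s\simeq b_w$, it follows that $|\nabla b(P_1)|\ge h^2$. By \eqref{khat}, the function $\hat k_2$ computed from $\hat U$ therefore satisfies
\begin{equation}\label{simple}
\hat k_2(\bar y)=0,\qquad|\nabla_y\hat k_2(\bar y)|\ge h^N .
\end{equation}

At $\bar x$ we have $k_1=1/\A_U$. Changing signs if necessary, we assume $k_1=-1/R$ with $R>0$. From $|\hat k_1|\le C$ and \eqref{almost},
\begin{equation}\label{R}
c\ell/\kappa\le R\le2\kappa/h .
\end{equation}
Choose Euclidean coordinates in which $\bar x=0$ and $\nu_U(\bar x)=\e$. Put $O\coloneqq(0,R)$ and $\bar m\coloneqq m_U(\bar x)$. Let $S$ be the non-increasing function of $|x-O|$ with $S(0)=U(0)$ and
\[
|\nabla S|^{p-1}=m_S\coloneqq\Bigl(\frac{(1+\bar m)R}{|x-O|}-1\Bigr)_+ .
\]
Away from $O$, it is a weak solution to \eqref{E} with zero force and stress $\sigma_S=-(1+\bar m)R(x-O)/|x-O|^2$.

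At $\bar x$, the functions $S$ and $U$ have the same gradient and the same $k_1$ and $k_2$. By the equation, they have the same Hessian. Let $\hat S$ be obtained from $S$ by the rescaling that turns $u$ into $\hat u$. Since $\ell\le C\kappa R$, there is $c_3=c_3(p)\in(0,1/8)$ such that $|\nabla\hat S-\e|<4\varepsilon$ in $B_{2c_3}(\bar y)$. By elliptic regularity, $\hat S$ is bounded in $C^4(B_{c_3}(\bar y))$. We put
\[
g\coloneqq\hat u-\hat S .
\]

\begin{lemma}\label{six}
There are $\eta\ge h^N$ and points $y^0,\dots,y^5\in B_{c_3}(\bar y)$, lying in cyclic order on six distinct rays from $\bar y$, such that
\[
(-1)^jg(y^j)\ge9\eta,\qquad(-1)^jg\ge-\eta\ \text{ on the segment }[\bar y,y^j].
\]
\end{lemma}

\begin{proof}
The function $\hat U-\hat S$ vanishes to second order at $\bar y$. Let $Q$ be its cubic Taylor polynomial there. Since $k_2$ vanishes identically for $S$, \eqref{khat} and \eqref{simple} give $|\nabla^3Q|\ge h^N$. Differentiating the equations of $\hat U$ and $\hat S$ at $\bar y$ and subtracting, we find $\partial_{ij}F_\kappa(\nabla\hat U(\bar y))\,\partial_{ij}Q=0$.

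So there is a linear complex coordinate $\zeta$, centered at $\bar y$ and bi-Lipschitz with constant $C$, in which $Q=q\operatorname{Re}\zeta^3$ with $h^N\le q\le C$. Put $t\coloneqq hq$ and $\eta\coloneqq qt^3/10$. On $\{|\zeta|\le t\}$ we have $|g-Q|\le C\kappa+Ct^4\le\eta$. The points $\zeta=te^{ij\pi/3}$ have the required properties.
\end{proof}

\subsection{A hexagon with four sign changes}
Apply \eqref{Hlarge} and Proposition \ref{crude}(ii) at $x_*$ with the parameter $\kappa h^{-3}$, noting that $(\kappa h^{-3})^{2+2\beta}\ge\kappa^2h^{-5}$. Since $|\nu(x_*)-\e|\le\kappa$, we obtain a number $\lambda=C\kappa h^{-3}$ such that
\begin{equation}\label{cone}
|\partial_1u|\le\lambda\,\partial_2u\quad\text{and}\quad m\le\lambda^2\quad\text{in }E\bigl(x_*,\nu(x_*);\kappa h^{-3},c\kappa^2h^{-5}\bigr).
\end{equation}
The number $\lambda$ is small, and $\bar m\le\lambda^2$. Introduce coordinates $X$ by $x=(R\lambda X_1,R\lambda^2X_2)$. With $K\coloneqq4^{p-1}+3$, define a hexagon and a rectangle by
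\[
\mathcal D\coloneqq\bigl\{2|X_1|-K<X_2<K-1+\bigl||X_1|-1\bigr|\bigr\}\ \Subset\ \mathcal Q\coloneqq\{|X_1|,|X_2|<3K\}.
\]
By \eqref{R}, $c\ell h^{-3}\le R\lambda\le C\kappa^2h^{-4}$. So, for small $h$, the hexagon contains $\Phi(B_1)$, and $\mathcal Q$ lies in the ellipse in \eqref{cone}. Also $O\notin\overline{\mathcal Q}$, and
\begin{equation}\label{mS}
m_S=\bigl(\bar m+\lambda^2(X_2-X_1^2/2)+\mathcal O(\lambda^4)\bigr)_+\quad\text{in }\mathcal Q .
\end{equation}

\begin{lemma}\label{four}
Along both the upper and the lower boundary of $\mathcal D$, the function $u-S$ is non-decreasing as $|X_1|$ increases. Hence each superlevel set of $u-S$ in $\partial\mathcal D$ has at most two components.
\end{lemma}

\begin{proof}
It suffices to consider $X_1\ge0$, where there are three sides. Directions refer to the $x$-coordinates.

The lower side has direction $(1,2\lambda)$, so $u$ is non-decreasing on it by \eqref{cone}. On this side $X_2-X_1^2/2\le2-K<-2$, so $S$ is constant by \eqref{mS}.

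The upper side with $X_1\ge1$ has direction $(1,\lambda)$, so $u$ is again non-decreasing. There $(x-O)\cdot(1,\lambda)=R\lambda(X_1-1)+\lambda x_2\ge0$, so $S$ is non-increasing.

The upper side with $X_1\le1$ has direction $(1,-\lambda)$. Put $v\coloneqq\lambda^{2/(p-1)}$. By \eqref{cone}, $|\nabla u\cdot(1,-\lambda)|\le2\lambda v$. By \eqref{mS}, $m_S\ge4^{p-1}\lambda^2$ on this side, that is, $|\nabla S|\ge4v$. Since $(x-O)\cdot(1,-\lambda)\ge\frac\lambda2|x-O|$, we get $\nabla S\cdot(1,-\lambda)\le-2\lambda v$.
\end{proof}

\subsection{Proof of Proposition \ref{minimum}}
Write $\hat{\mathcal D}\coloneqq\Phi^{-1}(\mathcal D)$ and $\hat{\mathcal Q}\coloneqq\Phi^{-1}(\mathcal Q)$. The next lemma replaces the comparison principle, which does not apply directly because $u$ and $S$ have different forces.

\begin{lemma}\label{paths}
Each $y^j$ is joined to $\partial\hat{\mathcal D}$ by a path in the closure of $\hat{\mathcal D}$ on which $(-1)^jg>2\eta$.
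\end{lemma}

\begin{proof}
The convex set $\hat{\mathcal Q}$ has diameter at most $h^{-N}$. By \eqref{cone} and the formula for $S$, we have $|\nabla g|\le h^{-N}$ there, and so $|g|\le h^{-N}$.

Let $G$ be the component of $\hat{\mathcal Q}\cap\{(-1)^jg>2\eta\}$ that contains $y^j$. If the lemma fails, then $G\subset\hat{\mathcal D}$. The function $\varphi\coloneqq((-1)^jg-2\eta)\mathbf 1_G$ is then Lipschitz, with compact support in $\hat{\mathcal Q}$. Test the equation $-\divx(\sigma-\sigma_S)=f$ with $(-1)^j\varphi\circ\Phi^{-1}$. By monotonicity, $(\sigma-\sigma_S)\cdot(\nabla u-\nabla S)\ge0$ a.e. We keep only the part of the integral over $\Phi(B_{c_3}(\bar y))$, where \eqref{frame} and the uniform convexity of $F_\kappa$ apply. This gives
\[
c\int_{B_{c_3}(\bar y)}|\nabla\varphi|^2\le\frac\ell\kappa\int_{\hat{\mathcal Q}}\varphi\le\kappa h^{-N}.
\]
On this disc $|\nabla\varphi|\le1$, $\varphi(\bar y)=0$ and $\varphi(y^j)\ge7\eta$. By Morrey's inequality,
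\[
\eta^4\le C\int_{B_{c_3}(\bar y)}|\nabla\varphi|^4\le C\kappa h^{-N}.
\]
Since $\eta\ge h^N$ and $\kappa=\rho^8$, this contradicts the choice of $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minimum}]
By Lemma \ref{four}, two of the three paths with even $j$ end in the same component of $\{g>2\eta\}\cap\partial\hat{\mathcal D}$. After relabeling, they start at $y^0$ and $y^2$. So these two points are joined, in the closure of $\hat{\mathcal D}$, by a path on which $g>2\eta$. Adding the segments $[\bar y,y^0]$ and $[y^2,\bar y]$, we obtain a closed curve $\Gamma$ on which $g\ge-\eta$.

On the broken line from $y^1$ through $\bar y$ to $y^3$ we have $g\le\eta$. This line therefore meets $\Gamma$ only at $\bar y$, where it crosses $\Gamma$ once. So the winding numbers of $\Gamma$ about $y^1$ and $y^3$ differ by one.

By Lemma \ref{paths}, however, both points are joined to $\partial\hat{\mathcal D}$ within $\{g<-2\eta\}$, and hence to the exterior of $\hat{\mathcal D}$ without meeting $\Gamma$. So both winding numbers are zero. This contradiction excludes the radial case. Together with Lemma \ref{nonradial}, it proves the proposition.
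\end{proof}

\section{Optimality of the exponents}\label{S6}
\begin{proof}[Proof of Proposition \ref{example}]
We solve \eqref{inverse} by separation of variables. Define $q_0\coloneqq1$ and
\[
q_{j+1}\coloneqq\Bigl(\frac4{(j+1)(1+(p-1)j)}-1\Bigr)q_j,\qquad
g_1\coloneqq\sum_{j\ge0}q_jm^j,\qquad g_2\coloneqq\sum_{j\ge0}\frac{q_jm^j}{1+(p-1)j}.
\]
The series converge for $|m|<1$ and satisfy
\[
(p-1)mg_2'=g_1-g_2,\qquad(1+m)g_1'=4g_2-g_1 .
\]
They begin with $g_1=1+3m+\cdots$ and $g_2=1+3m/p+\cdots$, and for $p=2$ there are no further terms. With $\nu=(\cos\theta,\sin\theta)$ and $\tau=\nu^\perp$, put
\[
X(\theta,m)\coloneqq g_1\sin2\theta\;\nu+2g_2\cos2\theta\;\tau
=\tfrac i2\bigl[(2g_2+g_1)e^{-i\theta}+(2g_2-g_1)e^{3i\theta}\bigr].
\]
Then \eqref{inverse} holds with $\A=(g_1-4g_2)\sin2\theta$ and $\B=2g_2'\cos2\theta$. The Jacobian of $X$ has absolute value $\A^2/(1+m)+(p-1)m\B^2$, which is positive for small $m>0$.

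For small $m\ge0$ we have $0<3(2g_2-g_1)\le2g_2+g_1$. Since $|z^3-z'^3|<3|z-z'|$ for distinct unit complex numbers, each curve $\Gamma_m\coloneqq X(\cdot,m)$ is a Jordan curve. It winds once clockwise about the origin. The curve $\Gamma_0$ is $(2\sin^3\theta,2\cos^3\theta)$, which bounds the astroid
\[
\mathcal A\coloneqq\{|x_1|^{2/3}+|x_2|^{2/3}\le2^{2/3}\}.
\]

Fix a small $m_1>0$. The Jacobian has one sign. So the number of preimages in $\{0<m<m_1\}$ of a point off $\Gamma_0\cup\Gamma_{m_1}$ equals, up to a fixed sign, the difference of the two winding numbers, and is at most one. The map $X$ is open for $m>0$, and $X(0,m)\notin\mathcal A$. After decreasing $m_1$, we conclude that $\Gamma_{m_1}$ bounds a domain $\Omega\supset\mathcal A$, and that $X$ is a diffeomorphism from $\{0<m<m_1\}$ onto $\Omega\setminus\mathcal A$ which extends to a homeomorphism of the closures.

On $\Omega\setminus\mathcal A$ define
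\[
u\coloneqq m^{1/(p-1)}(g_1-g_2)\sin2\theta,\qquad\sigma\coloneqq(1+m)\nu .
\]
The equations for $g_1$ and $g_2$ give $du=m^{1/(p-1)}\nu\cdot dX$, that is, $\nabla u=m^{1/(p-1)}\nu$. Inverting \eqref{inverse} gives $\divx\sigma=0$. On $\mathcal A$ define
\[
u\coloneqq0,\qquad\sigma\coloneqq\bigl((x_2/2)^{1/3},(x_1/2)^{1/3}\bigr).
\]
This field is divergence-free, has length at most one, and equals $\nu$ on $\partial\mathcal A$. So $\sigma$ is continuous and divergence-free in $\Omega$, and $u\in C^1(\Omega)$ is a weak solution to \eqref{E} with $f=0$ and facet $\mathcal A$.

Near the cusp $x_0\coloneqq(0,2)$, which corresponds to $\theta=m=0$,
\[
X_1=\mathcal O(|\theta|m+|\theta|^3),\qquad X_2=2+\frac6pm-3\theta^2+\mathcal O\bigl((m+\theta^2)^2\bigr).
\]
By the implicit function theorem, $X_2=2$ along a curve $m=\frac p2\theta^2+\mathcal O(\theta^4)$. On this curve $|X-x_0|\le C|\theta|^3$, while $|\nabla u|\ge c|\theta|^{2/(p-1)}$ and $|\nu-\nu(x_0)|\ge c|\theta|$. This proves the two lower bounds. Finally, $\partial\{u>0\}$ contains the arc of the astroid with $0\le\theta\le\pi/2$, on which $x_1$ is comparable to $(2-x_2)^{3/2}$. So this curve is no better than $C^{1,1/2}$ at $x_0$.
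\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}\small
\bibitem{ATU} D.~J. Ara\'ujo, E.~V. Teixeira and J.~M. Urbano, \emph{A proof of the $C^{p'}$-regularity conjecture in the plane}, Adv. Math. 316 (2017), 541--553.
\bibitem{Ar} G. Aronsson, \emph{On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$}, Manuscripta Math. 47 (1984), 133--151.
\bibitem{BDGP} V. B\"ogelein, F. Duzaar, R. Giova and A. Passarelli di Napoli, \emph{Higher regularity in congested traffic dynamics}, Math. Ann. 385 (2023).
\bibitem{Br1} H. Brezis, \emph{Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations}, in Contributions to Nonlinear Functional Analysis, Academic Press, 1971, 101--156.
\bibitem{Br2} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.
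\bibitem{Bru} K.~K. Brustad, \emph{Infinity-harmonic functions in the plane: Regularity by injectivity}, arXiv:2606.08257.
\bibitem{CMP} P. Cardaliaguet, S. Munoz and A. Porretta, \emph{Free boundary regularity and support propagation in mean field games and optimal transport}, arXiv:2308.00314.
\bibitem{CF} M. Colombo and A. Figalli, \emph{Regularity results for very degenerate elliptic equations}, J. Math. Pures Appl. 101 (2014), 94--117.
\bibitem{CE} M.~G. Crandall and L.~C. Evans, \emph{A remark on infinity harmonic functions}, Electron. J. Differ. Equ. Conf. 6 (2001), 123--129.
\bibitem{Cr} R.~V. Craster, \emph{Solutions for Herschel--Bulkley flows}, Quart. J. Mech. Appl. Math. 48 (1995), 343--374.
\bibitem{DL} G. Duvaut and J.-L. Lions, \emph{Inequalities in Mechanics and Physics}, Springer, 1976.
\bibitem{FO} R. Finn and R. Osserman, \emph{On the Gauss curvature of non-parametric minimal surfaces}, J. Analyse Math. 12 (1964), 351--364.
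\bibitem{FS} M. Fuchs and G. Seregin, \emph{Variational Methods for Problems from Plasticity Theory and for Generalized Newtonian Fluids}, Lecture Notes in Math. 1749, Springer, 2000.
\bibitem{GiT} Y. Giga and S. Tsubouchi, \emph{Continuity of derivatives of a convex solution to a perturbed one-Laplace equation by $p$-Laplacian}, Arch. Ration. Mech. Anal. 244 (2022), 253--292.
\bibitem{GT} D. Gilbarg and N.~S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{IM} T. Iwaniec and J.~J. Manfredi, \emph{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana 5 (1989), 1--19.
\bibitem{KS} D. Kinderlehrer and G. Stampacchia, \emph{An Introduction to Variational Inequalities and Their Applications}, Academic Press, 1980.
\bibitem{MM} P.~P. Mosolov and V.~P. Miasnikov, \emph{Variational methods in the theory of the fluidity of a viscous-plastic medium}, J. Appl. Math. Mech. 29 (1965), 545--577.
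\bibitem{Mu} S. Munoz, \emph{Optimal regularity at the free boundary in one-dimensional first-order mean field games}, arXiv:2605.06871.
\bibitem{SV} F. Santambrogio and V. Vespri, \emph{Continuity in two dimensions for a very degenerate elliptic equation}, Nonlinear Anal. 73 (2010), 3832--3841.
\bibitem{Sa} O. Savin, \emph{$C^1$ regularity for infinity harmonic functions in two dimensions}, Arch. Ration. Mech. Anal. 176 (2005), 351--361.
\bibitem{Sp} H. Spohn, \emph{Surface dynamics below the roughening transition}, J. Physique I 3 (1993), 69--81.
\bibitem{T1} S. Tsubouchi, \emph{Continuous differentiability of a weak solution to very singular elliptic equations involving anisotropic diffusivity}, arXiv:2208.14640.
\bibitem{T2} S. Tsubouchi, \emph{Continuity of the spatial gradient of weak solutions to very singular parabolic equations involving the one-Laplacian}, arXiv:2306.06868.
\bibitem{T3} S. Tsubouchi, \emph{Gradient continuity for the parabolic $(1,p)$-Laplace system}, arXiv:2503.16808.
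\bibitem{Xu} K. Xu, \emph{Infinity-harmonic functions and inverse mean curvature flow clusters}, arXiv:2607.06698.
\end{thebibliography}
\end{document}
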